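\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
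\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}

\title[Dimerization and spin gap]{Dimerization and spin gap in $O(n)$-invariant chains and ladders for all $n\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $O(n)$-invariant quantum spin chain whose loop representation has crosses of intensity $u$ and double bars of intensity $1-u$. For every $n\ge4$ and every $u<\frac12$ we prove that it has a spin gap and breaks translation symmetry. For $u>0$ this was known only for very large $n$. The spin gap holds on ladders and cylinders of every width, and the symmetry breaking on those of every odd width. The proof uses no expansion. It rests on a general theorem: an $SU(2)$-invariant chain which satisfies Gaussian domination has a spin gap if and only if the expectation of the Lieb--Schultz--Mattis twist does not tend to zero.
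\end{abstract}

\maketitle

\section{Introduction}

Up to an additive constant, an $O(n)$-invariant interaction between two spins with values in $\CC^n$ is a combination of the operators
\[
T\ket{a,b}=\ket{b,a},\qquad P=\sum_{a,b=1}^n\ket{a,a}\bra{b,b}.
\]
Our basic example is the chain
\begin{equation}\label{eq:chain}
H=-\sum_x\big[uT_{x,x+1}+(1-u)P_{x,x+1}\big],\qquad u\in[0,1).
\end{equation}
It is represented by random loops of weight $n$, built from crosses of intensity $u$ and double bars of intensity $1-u$ \cite{toth,AN,U}. It is expected to \emph{dimerize} for every $n\ge3$ and every $u\in[0,1)$: its ground states should have a gap and period two.

At $u=0$ the loops do not cross and are the interfaces of a random-cluster model. There dimerization is known for all $n\ge3$, by work of Aizenman, Duminil-Copin and Warzel \cite{ADCW} following \cite{AN,NU}. For $u>0$ the random-cluster structure and its correlation inequalities are lost. The two available results are the cluster expansion of Bj\"ornberg, M\"uhlbacher, Nachtergaele and Ueltschi \cite{BMNU} and the repair argument of Bj\"ornberg and Ryan \cite{BR}. Both perturb around a configuration of short loops, and both need $n$ to exceed a large, unspecified threshold. (Those papers write the Hamiltonian in terms of the projector $P/n$. Our parameter $u$ is that of the loop model in \cite{BR}.) The question of the true threshold is raised in \cite{BR}.

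We show that $n\ge4$ suffices whenever $u<\frac12$. The argument never assumes that the loops are short, and for this reason it also applies to ladders of arbitrary width.

\subsection{Main theorems}

Let $G$ be a finite graph. The edges of $\ZZ\times G$ in the direction of $\ZZ$ are called \emph{legs}, and a set $\{x\}\times G$ is called a \emph{rung}. Let
\begin{equation}\label{eq:ladder}
H=-\sum_e\big[s_eT_e+t_eP_e\big],\qquad s_e,t_e\ge0,
\end{equation}
where the couplings are invariant under the unit shift along $\ZZ$. We write $H_N$ for this Hamiltonian on $\ZZ_{2N}\times G$, and $E_N$ for its lowest eigenvalue. A \emph{periodic ground state} is a $2\ZZ$-invariant state on $\ZZ\times G$ of minimal energy density. The rotations are generated by $L^{ab}=-i(\ket a\bra b-\ket b\bra a)$.

\begin{theorem}[Dimerization and spin gap]\label{thm:main}
Let $n\ge4$ and suppose that $s_e<t_e$ on all legs. There are $\mu,c,C>0$ such that the following hold.
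\begin{enumerate}
\item For all large $N$,
\[
H_N-E_N\ \ge\ \mu\,\Big|\sum_{z\in\ZZ_{2N}\times G}L^{12}_z\Big|.
\]
In particular, every eigenvector with energy below $E_N+\mu$ is $SO(n)$-invariant.
\item Every periodic ground state $\om$ is $SO(n)$-invariant, and its GNS Hamiltonian is at least $\mu$ on the orthogonal complement of the $SO(n)$-invariant vectors. If $A,B$ are local operators with supports $X,Y$, and the average of $B$ over $SO(n)$ is zero, then
\[
|\om(AB)|\le C\|A\|\,\|B\|\,|X|\,|Y|\,\e^{-c\dist(X,Y)}.
\]
\item If $G$ has an odd number of vertices, then no extremal periodic ground state is invariant under the unit shift. Thus there are two distinct such states which are translates of each other.
\end{enumerate}
All three statements apply to the chain \eqref{eq:chain} for $n\ge4$ and $0\le u<\frac12$.
\end{theorem}

We deduce this from a criterion which does not involve loops. Consider a chain of \emph{cells} $x\in\ZZ$, each with the same finite-dimensional Hilbert space. Each cell carries spin operators $S^1,S^2,S^3$ with integer spectrum and $[S^1,S^2]=iS^3$ (and cyclically). Let $h$ be a self-adjoint operator on cells $0,1$ which commutes with each $S^a_0+S^a_1$, and let $\tau_x$ be the shift by $x$ cells. On the ring $\ZZ_N$ put
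\[
H_N=\sum_x\tau_xh,\qquad E_N=\min\operatorname{spec}H_N,\qquad K_N=H_N-E_N.
\]
Let $\cG$ be the set of shift-invariant states of the infinite chain which minimize $\om(h)$. For a one-cell operator $M$ write $M(f)=\sum_xf(x)M_x$. The model \eqref{eq:ladder} has this form, with two consecutive rungs as a cell and with $S^1,S^2,S^3$ the sums of $L^{23},L^{31},L^{12}$ over the cell.

The chain satisfies \emph{Gaussian domination} if there is $\chi\in(0,\infty)$ such that
\begin{equation}\label{eq:GD}
S^3(f)\le K_N+\chi\sum_xf(x)^2\qquad\text{for all $N\ge2$ and all }f:\ZZ_N\to\RR.
\end{equation}
It has a \emph{spin gap} if there is $\mu>0$ such that $K_N\ge\mu|S^3(1)|$ for all large $N$. A \emph{profile} is a continuous, piecewise linear function $\varphi:\RR\to\RR$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. The corresponding \emph{twist} is
\[
U_\ell(\varphi)=\exp\Big(2\pi i\sum_{0\le x<\ell}\varphi(x/\ell)S^3_x\Big).
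\]

\begin{theorem}[Twist criterion]\label{thm:twist}
Assume \eqref{eq:GD}. The following are equivalent.
\begin{enumerate}
\item[(i)] The chain has a spin gap.
\item[(ii)] For every extremal $\om\in\cG$ there is a profile $\varphi$ with $\limsup_{\ell\to\infty}|\om(U_\ell(\varphi))|>0$.
\item[(iii)] For every extremal $\om\in\cG$ and the linear profile $\varphi$, we have $|\om(U_\ell(\varphi))|\to1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The full conjecture for \eqref{eq:chain} remains open in three respects.
\begin{itemize}
\item We do not treat $n=3$. Theorem \ref{thm:twist} applies there for $u<\frac12$, but we cannot verify (ii).
\item We do not treat $u\ge\frac12$ unconditionally. The hypothesis $s_e<t_e$ is used only to prove \eqref{eq:GD}, so for $n\ge4$ the conclusions of Theorem \ref{thm:main} hold at every $u<1$ at which \eqref{eq:GD} holds.
\item We prove no gap among $SO(n)$-invariant excitations, and we do not show that there are only two extremal states. For the chain at large $n$, the full gap is obtained in \cite{BR}.
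\end{itemize}
\end{remark}

\subsection{Background}

The expected phase diagram of $O(n)$-invariant chains is described in \cite{TZX,BMNU,BR}. Theorem \ref{thm:main} must fail at $n=2$, where \eqref{eq:chain} is the critical XXZ chain. On a wide ladder the model is expected to be a weakly coupled sigma model, with a correlation length which may be exponentially large in the width. The spin gap is then an instance of mass generation by a non-abelian symmetry.

The corresponding problem for classical $O(n)$ spins in the plane was recently solved in \cite{OAI1,DHY,Li}. Our strategy has the same outline as that of \cite{Li}: a lower bound on a twisted partition function forces a stiffness to vanish. The classical proof changes variables in a positive measure on spins and uses correlation inequalities, and neither tool is available here.

The twist operator comes from \cite{LSM,AL}. Its expectation is widely used to tell insulators from conductors \cite{RS,NT}, in the spirit of Kohn's criterion \cite{Kohn}. It is well known that a gap forces this expectation to have modulus close to one; see \cite{Tasaki,SZYF}. The content of Theorem \ref{thm:twist} is the converse. It applies to the Heisenberg antiferromagnet of any spin, with cells of two sites, since that model satisfies \eqref{eq:GD} \cite{DLS,KLS}. Haldane's conjecture \cite{Haldane} is proved for spin $1$ in \cite{OAI2}. For higher integer spin, Theorem \ref{thm:twist} reduces the spin gap to (ii), which we do not prove.

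Our argument has three steps.
\begin{enumerate}
\item In the loop model, the twist gives each loop a weight $1-\frac2n+\frac2n\cos\alpha$. This is non-negative for all $\alpha$ exactly when $n\ge4$. A Mermin--Wagner estimate in the style of \cite{MS,KT} shows that few loops have a weight far from $1$. This proves (ii).
\item Condition (ii) implies that a Drude weight vanishes. We define it by the variational formula familiar from non-gradient lattice gases \cite{Spohn}.
\item A vanishing Drude weight makes it cheap to measure the spin in large blocks, by the IMS localization formula. Together with the non-abelian symmetry, this lets us improve \eqref{eq:GD} scale by scale until it becomes a spin gap.
\end{enumerate}
The passage from bounded charge fluctuations to broken translation symmetry follows an idea of \cite{AN,AGL}.

\subsection{Organization of the paper}

Section \ref{sec:frame} collects facts about ground states, introduces the loop model, and states our estimate on the twist, Proposition \ref{prop:loop}. It ends by deriving Theorem \ref{thm:main} from that estimate and Theorem \ref{thm:twist}. Proposition \ref{prop:loop} is proved in Section \ref{sec:loop} and Theorem \ref{thm:twist} in Section \ref{sec:gap}.

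Constants $c,C>0$ may change from line to line. They depend only on the model unless stated otherwise. We write $\nabla f(x)=f(x+1)-f(x)$.

\section{Probabilistic framework}\label{sec:frame}

\subsection{Ground states}

This subsection concerns the general chain of Theorem \ref{thm:twist}. We use the following standard facts \cite[Sections 4.3 and 6.2]{BraRob}. The set $\cG$ is compact and convex, and each of its elements is a mixture of extremal ones. Each $\om\in\cG$ satisfies $\om([H,A])=0$ for local $A$. In its GNS representation, with cyclic vector $\Om$, there is a Hamiltonian $H_\om\ge0$ with $H_\om A\Om=[H,A]\Om$, and the vectors $A\Om$ form a core. An extremal $\om$ is ergodic:
\[
\frac1r\sum_{0\le x<r}(\tau_xA)\Om\to\om(A)\Om .
\]
Write $e_0$ for the value of $\om(h)$ on $\cG$. Restricting and periodically extending states shows that $|E_N-Ne_0|\le C$, and that $\sum_{x\in I}\tau_x(h-e_0)\ge-C$ for every interval $I$.

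\begin{lemma}\label{lem:compact}
Let $A$ be local and self-adjoint, with $\om(A)<\alpha$ for all $\om\in\cG$. There is $C_A$ such that, for large $N$ and every union $\Lambda\subset\ZZ_N$ of $m\ge1$ intervals,
\[
\sum_{x\in\Lambda}\tau_xA\le\alpha|\Lambda|+C_A(K_N+m).
\]
\end{lemma}

\begin{proof}
By compactness there is $b>0$ such that $\om(A)\le\alpha+b(\om(h)-e_0)$ for all shift-invariant states $\om$. Apply this to the shift average of the periodic extension of a state on an interval $I$. This gives
\[
\sum_{x\in I}\tau_x\big(A-\alpha-b(h-e_0)\big)\le C_A'.
\]
Sum over the components of $\Lambda$. The lower bound on the components of the complement gives $\sum_{x\in\Lambda}\tau_x(h-e_0)\le K_N+Cm$.
\end{proof}

Call a self-adjoint one-cell operator $M$ \emph{dominated} if $M_0+M_1$ commutes with $h$ and \eqref{eq:GD} holds, for some $\chi$, with $M$ in place of $S^3$. The dominated operators form a real vector space which is invariant under the symmetries of $h$.

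\begin{lemma}\label{lem:dom}
Let $M$ be dominated and $\om\in\cG$.
\begin{enumerate}
\item[(a)] For finitely supported $f$ we have $M(f)\le H_\om+\chi\sum_xf(x)^2$.
\item[(b)] Let $g_t(x)$ be compactly supported in $\ZZ\times[0,\infty)$, continuous and piecewise $C^1$ in $t$, with $|\nabla g_t|\le1$. Then
\[
\om\big(\e^{M(g_0)}\big)\le\exp\Big(C\int_0^\infty\sum_x\big(|\nabla g_t(x)|^2+|\partial_tg_t(x)|^2\big)\dd t\Big).
\]
\item[(c)] If $f$ is supported in an interval of length $r$ and $|\nabla f|\le1/r$, then $\om(\e^{\pm M(f)})\le C$. In particular, each moment of $M(f)$ is bounded uniformly in $r$.
\item[(d)] The state $\om$ is invariant under the rotations generated by $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A$ be local. We may assume that $A$ and $f$ are supported in $\{1,\dots,R-2\}$. For small $\eps$ put $A_1=\eps A$ and $A_0=(1-\eps^2A^*A)^{1/2}$. On the ring of $N=mR$ cells, start from the restriction of $\om$ to $N$ consecutive cells, in which $K_N$ has mean at most $C$. In each of the $m$ blocks of length $R$, perform the measurement whose Kraus operators are the translates of $A_0,A_1$. Since $\om([H,A_0])=0$, each measurement raises the mean energy by $\eps^2\om(A^*[H,A])+O(\eps^4)$.

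Given the outcomes, apply \eqref{eq:GD} with the field which is the translate of $f$ in the blocks with outcome $1$, and zero elsewhere. Average over the outcomes, divide by $m\eps^2$, and let $m\to\infty$ and then $\eps\to0$. The result is
\[
\om(A^*M(f)A)\le\om(A^*[H,A])+\chi\,\om(A^*A)\sum_xf(x)^2.
\]

(b) Let $\Phi_t=\e^{-M(g_t)}\e^{-tH_\om}\e^{M(g_0)}\Om$. We have $\e^{-M(g_t)}H_\om\e^{M(g_t)}=H_\om+B_t$ with $B_t$ bounded. The part of $B_t$ which is linear in $\nabla g_t$ is anti-Hermitian, so the Hermitian part of $B_t$ has norm at most $C\sum_x|\nabla g_t|^2$. By (a),
\[
\tfrac12\partial_t\|\Phi_t\|^2=-\Re\langle\Phi_t,(H_\om+M(\partial_tg_t)+B_t)\Phi_t\rangle\le C\|\Phi_t\|^2\sum_x\big(|\nabla g_t|^2+|\partial_tg_t|^2\big).
\]
Since $\Phi_0=\Om$, and $\langle\Om,\Phi_t\rangle=\om(\e^{M(g_0)})$ for large $t$, the claim follows.

(c) Take $g_t=\pm(1-t/r)_+f$ in (b).

(d) We may assume that $\om$ is extremal. For local self-adjoint $A$ let $\bar A=\frac1r\sum_{0\le x<r}\tau_xA-\om(A)$. Let $f$ be a trapezoid of slope $1/r$ which equals $1$ on the support of $\bar A$. Then
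\[
|\om([M(1),A])|=|\om([M(f),\bar A])|\le2\|M(f)\Om\|\,\|\bar A\Om\|,
\]
which tends to zero by (c) and ergodicity.
\end{proof}

In the next lemma the symmetry group is either $SU(2)$ or, for the model \eqref{eq:ladder}, $SO(n)$. In both cases its Lie algebra is spanned by conjugates of $S^3$. Under \eqref{eq:GD} all its generators are therefore dominated, and every $\om\in\cG$ is invariant by Lemma \ref{lem:dom}(d).

\begin{lemma}\label{lem:conseq}
Assume \eqref{eq:GD} and a spin gap $\mu$, and let $\om\in\cG$.
\begin{enumerate}
\item[(a)] $H_\om\ge\mu$ on the orthogonal complement of the invariant vectors.
\item[(b)] The bound on $\om(AB)$ in Theorem \ref{thm:main}(2) holds whenever $B$ has zero group average.
\item[(c)] $\om(S^3(1_I)^2)\le C$ for all intervals $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A$ be local with $[S^3(1),A]=qA$, and repeat the measurement in the proof of Lemma \ref{lem:dom}(a). Since $\om(S^3_0)=0$, the mean of $S^3(1)$ afterwards is $m\eps^2q\,\om(A^*A)$. The spin gap thus gives $\om(A^*[H,A])\ge\mu|q|\,\om(A^*A)$. So the generator corresponding to $S^3$ annihilates the spectral subspace $\{H_\om<\mu\}$. That subspace is invariant under the group, so all generators annihilate it.

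(b) This is the clustering argument of \cite{HK,NS}. Let $r=\dist(X,Y)\ge1$ and let $\alpha_t$ be the dynamics. Write $\om([A,\alpha_tB])=\int\e^{iEt}\dd\nu(E)$. By (a), applied to $B\Om$ and $B^*\Om$, the measure $\nu$ lives on $\{|E|\ge\mu\}$, and $2\om(AB)=\int\operatorname{sgn}E\dd\nu$. Its total variation is at most $2\|A\|\|B\|$. For $|E|\ge\mu$,
\[
\Big|\operatorname{sgn}E-\frac1{\pi i}\,\mathrm{p.v.}\!\int\e^{iEt}\e^{-t^2/r}\frac{\mathrm dt}t\Big|\le\e^{-\mu^2r/4}.
\]
It remains to bound $\int|\om([A,\alpha_tB])|\e^{-t^2/r}|t|^{-1}\dd t$. For $|t|\le r/2v$ use the Lieb--Robinson bound
\[
\|[A,\alpha_tB]\|\le C\|A\|\|B\||X||Y|(\e^{v|t|}-1)\e^{-r},
\]
and for larger $|t|$ use the Gaussian factor.

(c) By (b), $\om(S^3_0S^3_x)$ decays exponentially. If $\kappa$ is its sum over $x$, then
\[
\om(S^3(f)^2)=\kappa\sum_xf(x)^2+O\Big(\sum_x|\nabla f(x)|^2\Big).
\]
Lemma \ref{lem:dom}(c), applied to wide tent functions, forces $\kappa=0$. Now take $f=1_I$.
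\end{proof}

\subsection{Loop model}

We now turn to \eqref{eq:ladder}. The following is the Gaussian domination of \cite{DLS,KLS}; reflection positivity in this range of couplings was noted in \cite{U}.

\begin{lemma}\label{lem:RP}
If $s_e<t_e$ on all legs, then \eqref{eq:GD} holds with $\chi=\sum_e(t_e-s_e)^{-1}$, the sum being over the legs between two given consecutive rungs.
\end{lemma}

\begin{proof}
We use the following consequence of \cite[Theorem 4.1]{FILS}. For self-adjoint matrices $A,B,C_i,D_i$, let $E(A,B,C,D)$ be the lowest eigenvalue of $A\otimes1+1\otimes\bar B-\sum_iC_i\otimes\bar D_i$, where the bar denotes complex conjugation. Then
\begin{equation}\label{eq:RP}
2E(A,B,C,D)\ge E(A,A,C,C)+E(B,B,D,D).
\end{equation}
Let $(X_i)$ be a Hilbert--Schmidt orthonormal basis of the real symmetric matrices. Then
\[
sT+tP=(t+s)\sum_iX_i\otimes\bar X_i+\kappa\sum_{a<b}L^{ab}\otimes\overline{L^{ab}},\qquad\kappa=\tfrac12(t-s).
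\]
Write $L=L^{12}$, so that $\bar L=-L$. Given $\phi:\ZZ_{2N}\to\RR$, form $H(\phi)$ by adding $-\phi_x(L_z+L_{z'})+\phi_x^2/2\kappa_e$ to $H_N$ for each leg $e=zz'$ between rungs $x$ and $x+1$. Together with the term $\kappa_eL_zL_{z'}$ of $H_N$, this equals
\[
\tfrac12\kappa_e(C\otimes1-1\otimes\bar D)^2-\tfrac12\kappa_e(L_z^2+L_{z'}^2),\qquad C=L-\frac{\phi_x}{2\kappa_e},\quad D=L+\frac{\phi_x}{2\kappa_e}.
\]
Cut the ring through two antipodal sets of legs. Then \eqref{eq:RP} bounds the ground energy of $H(\phi)$ from below by the mean of those for two reflected fields. Each of these vanishes on the cuts, agrees with $\phi$ on one half, and is minus its mirror image on the other.

Among the fields with values in a given finite set which is symmetric and contains $0$, take a minimizer of the ground energy with the fewest non-zero values. If it had a non-zero value, cutting there would produce a minimizer with fewer. Hence $H(\phi)\ge E_N$ for all $\phi$. Take $\phi_{2x}=f(x)$ and $\phi_{2x+1}=0$.
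\end{proof}

We recall the loop representation \cite{AN,U}. On each edge $e$ of $\ZZ_{2N}\times G$, place crosses and double bars at Poisson times in the circle $[0,\beta)$, with intensities $s_e$ and $t_e$. A trajectory moves vertically along a site and jumps to the other end of each link that it meets. It keeps its vertical direction at a cross and reverses it at a double bar. The trajectories form loops, and the Poisson law is reweighted by $n^{\#\text{loops}}$.

Let $\cB$ be an orthonormal basis of $\CC^n$ which is closed under complex conjugation, so that $P=\sum_{b,b'\in\cB}\ket{b,\bar b}\bra{b',\bar b'}$. Orient each loop arbitrarily and give it an independent uniform label $b\in\cB$. The loop displays $b$ where it moves upwards and $\bar b$ where it moves downwards. Let $\sigma_t$ be the configuration displayed at time $t$. If $V$ is diagonal in the product basis, the Poisson expansion of the trace gives
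\begin{equation}\label{eq:FK}
\frac{\Tr\e^{-\beta(H_N-V)}}{\Tr\e^{-\beta H_N}}=\EE\exp\int_0^\beta V(\sigma_t)\dd t.
\end{equation}

A \emph{signed partition} of a finite set $\Lambda$ of sites is a partition of $\Lambda$ into blocks, together with a sign for each site. Its \emph{labelling} is obtained by choosing an independent uniform $b\in\cB$ for each block, and displaying $b$ at the positive sites of the block and $\bar b$ at the negative ones. Given the loops, $\sigma_t|_\Lambda$ is such a labelling. We need this structure in every periodic ground state, and not only in limits of the loop measure.

\begin{lemma}\label{lem:transfer}
Assume \eqref{eq:GD} and $n\ge4$, and let $\om\in\cG$. For every $\cB$ and $\Lambda$ there is a random signed partition of $\Lambda$ whose labelling has the same law as the outcome of measuring all sites of $\Lambda$ in the basis $\cB$, in the state $\om$.
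\end{lemma}

\begin{proof}
Let $A$ be a real function on $\cB^\Lambda$ with $|A|\le1$ whose mean is non-positive under the labelling of every signed partition. By the separating hyperplane theorem it suffices to show that $\om(A)\le0$. For a random variable $Z$ of the labelled loop model, write
\[
\Pi[Z]=\limsup_{N\to\infty}\limsup_{\beta\to\infty}\frac1{\beta N}\log\EE\,\e^Z,\qquad\text{and put}\quad Z_A=\int_0^\beta\sum_x(\tau_xA)(\sigma_t)\dd t.
\]
By \eqref{eq:FK}, with the restriction of $\om$ as a trial state, $\lambda\om(A)\le\Pi[\lambda Z_A]$ for $\lambda>0$.

We first bound the total length of long loops. Let $B$ be the sum of $\ket1\bra1-\frac1n$ over the sites of a cell. It has mean zero in every state of $\cG$, since these are $SO(n)$-invariant. Fix $\eps>0$. By Lemma \ref{lem:compact} there is $\kappa>0$ with $\kappa\sum_x\tau_xB\le K_N+\eps\kappa N+1$. So \eqref{eq:FK}, in the standard basis, gives $\Pi[\kappa Z_B]\le\eps\kappa$.

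Averaging over its label, a loop of vertical length $s$ contributes to $\EE\,\e^{\kappa Z_B}$ a factor which is at least $1$, by Jensen's inequality, and also at least $\frac1n\e^{3\kappa s/4}$. The latter exceeds $\e^{\kappa s/2}$ when $s$ is larger than some $s_0$. Call such loops long, and let $\cL$ be their total length. Then $\Pi[\kappa\cL/2]\le\eps\kappa$, and Jensen's inequality gives
\[
\Pi[t\cL]\le2\eps t\qquad\text{for }0<t\le\kappa/2.
\]

Changing the label of a loop of length $s$ changes $Z_A$ by at most $2|\Lambda|s$. Let $Z'$ be the average of $Z_A$ over the labels of the long loops, so that $Z_A\le Z'+2|\Lambda|\cL$. Given the loops, $Z'$ has non-positive mean. The bounded differences inequality then gives
\[
\EE[\e^{\lambda Z'}\mid\text{loops}]\le\exp(C\lambda^2|\Lambda|^2s_0\beta N).
\]
For small $\lambda$ we obtain $\lambda\om(A)\le C\lambda^2|\Lambda|^2s_0+4|\Lambda|\eps\lambda$. Divide by $\lambda$, and let $\lambda\to0$ and then $\eps\to0$.
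\end{proof}

\subsection{Main result for the loop model}

\begin{proposition}[Non-vanishing of the twist]\label{prop:loop}
Let $n\ge4$ and suppose that the model \eqref{eq:ladder} satisfies \eqref{eq:GD}. For every $\om\in\cG$ there is a profile $\varphi$ with $\limsup_{\ell\to\infty}|\om(U_\ell(\varphi))|>0$.
\end{proposition}

\subsection{Consequences for the quantum system}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemma \ref{lem:RP}, Proposition \ref{prop:loop} and Theorem \ref{thm:twist} give the inequality in the first part. The spectral subspace $\{K_N<\mu\}$ is then annihilated by $\sum_zL^{12}_z$. As it is invariant under $SO(n)$, it is annihilated by all generators. The second part follows from Lemmas \ref{lem:dom}(d) and \ref{lem:conseq}.

For the third part, let $R^a_x$ be the product over rung $x$ of the reflections $1-2\ket a\bra a$. We claim that every $\om\in\cG$ satisfies
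\begin{equation}\label{eq:string}
\om(R^a_0R^a_1\cdots R^a_{r-1})\ge c\qquad\text{for all $r$ and all $a$}.
\end{equation}
By rotation invariance we may take $a=n$. Apply Lemma \ref{lem:transfer} to the union $\Lambda$ of these $r$ rungs, using the standard basis with $\ket1,\ket2$ replaced by $(\ket1\pm i\ket2)/\sqrt2$. Let $\mathcal N$ be the number of blocks of odd size. The left side of \eqref{eq:string} equals $\EE(1-\frac2n)^{\mathcal N}$. The signs in a block of odd size have non-zero sum, so
\[
\frac2n\,\EE\,\mathcal N\le\om\Big(\Big(\sum_{z\in\Lambda}L^{12}_z\Big)^2\Big)\le C
\]
by Lemma \ref{lem:conseq}(c). Jensen's inequality now gives \eqref{eq:string}.

Suppose that $\om\in\cG$ is extremal and invariant under the shift $\vartheta$ by one rung. Measuring all sites in the standard basis gives a law $p$ which is invariant under $\vartheta$ and ergodic under $\vartheta^2$. By \eqref{eq:string} and the mean ergodic theorem, the unitary operator $F\mapsto R^a_0\,\vartheta F$ on $L^2(p)$ has a non-zero fixed vector $F_a$. Its modulus is invariant, hence a non-zero constant. Since $\prod_aR^a_0=(-1)^{|G|}=-1$, the product $F=\prod_aF_a$ satisfies $\vartheta F=-F$. Then $F$ is $\vartheta^2$-invariant, hence constant, hence zero. This is a contradiction.
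\end{proof}

\section{The twist in the loop model}\label{sec:loop}

In this section we prove Proposition \ref{prop:loop}. We regard the $L^{ab}$ as one-cell operators, by summing over the cell. Let $\ell=2^k$. For a dyadic interval $I=\{a,\dots,a+2^j-1\}\subset\{0,\dots,\ell-1\}$ with $1\le j\le k$, define the tent
\[
t_I(x)=2^{-j}\min(x-a,\,a+2^j-x)\,1_I(x).
\]
Put
\[
O_I=L^{12}(t_I)^2-L^{34}(t_I)^2,\qquad\bar O_j=2^{j-k}\sum_{|I|=2^j}O_I.
\]

\subsection{A Mermin--Wagner estimate}

\begin{lemma}\label{lem:MW}
For $\om\in\cG$ and $1\le j\le k$ we have $\om(\bar O_j^2)\le C2^{-c(k-j)}$.
\end{lemma}

\begin{proof}
The operators
\[
M=\tfrac12(L^{23}+L^{14}),\qquad X'=\tfrac12(L^{31}+L^{24}),\qquad X=\tfrac12(L^{12}+L^{34})
\]
satisfy the commutation relations of a spin, and they commute with $Y=\frac12(L^{12}-L^{34})$. All four are dominated. We have $O_I=4X(t_I)Y(t_I)=O^+_I+O^-_I$, where
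\[
O^\pm_I=2\big(X'(t_I)\pm iX(t_I)\big)Y(t_I)/(\pm i),\qquad[M(1),O_I^\pm]=\pm O_I^\pm.
\]
Let $I,I'$ have length $r=2^j$ and be at distance at least $mr$, where $m\ge2$. Put $B=O_I^\pm O_{I'}$. Both $B$ and $B^*$ are linear combinations of products of four commuting self-adjoint operators, each covered by Lemma \ref{lem:dom}(c). H\"older's inequality gives $\|B\Om\|+\|B^*\Om\|\le C$.

Fix $x_0\in I$ and let
\[
g_t(x)=\min\Big(\log m,\ \log_+\frac{mr}{\sqrt{(x-x_0)^2+t^2}}\Big).
\]
Then $g_0=\log m$ on $I$ and $g_0=0$ on $I'$. Lemma \ref{lem:dom}(b) gives $\om(\e^{sM(g_0)})\le m^{Cs^2}$ for $|s|\le1$. Taking $s$ small, we see that the spectral projection $\Pi$ onto $\{|M(g_0)|\ge\frac12\log m\}$ satisfies $\|\Pi\Om\|\le Cm^{-c}$.

The operator $B$ changes $M(g_0)$ by $\pm\log m$, so $(1-\Pi)B(1-\Pi)=0$. Therefore
\[
|\om(B)|\le\|\Pi\Om\|\big(\|B\Om\|+\|B^*\Om\|\big)\le Cm^{-c}.
\]
Hence $|\om(O_IO_{I'})|\le Cm^{-c}$. For nearby intervals, $|\om(O_IO_{I'})|\le C$ by Lemma \ref{lem:dom}(c). Average over $I$ and $I'$.
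\end{proof}

\subsection{Proof of Proposition \ref{prop:loop}}

Apply Lemma \ref{lem:transfer} to the cells $0,\dots,\ell-1$. We use the standard basis with $\ket1,\dots,\ket4$ replaced by $(\ket1\pm i\ket2)/\sqrt2$ and $(\ket3\pm i\ket4)/\sqrt2$. For a block $\gamma$, let $s_\gamma(x)\in\ZZ$ be the sum of the signs of its sites in cell $x$, and put $\gamma(f)=\sum_xf(x)s_\gamma(x)$. Then, jointly in $f$,
\begin{equation}\label{eq:zeta}
L^{12}(f)+iL^{34}(f)\quad\text{has the law of}\quad\sum_\gamma\zeta_\gamma\,\gamma(f).
\end{equation}
Given the signed partition, the $\zeta_\gamma$ are independent. Each takes each of the values $\pm1,\pm i$ with probability $1/n$, and is zero otherwise.

\emph{Step 1: few blocks have a fractional mean winding.} Put
\[
v_j(\gamma)=2^{j-k}\sum_{|I|=2^j}\gamma(t_I)^2.
\]
By \eqref{eq:zeta}, $\bar O_j$ is $\sum_\gamma v_j(\gamma)\Re\zeta_\gamma^2$ plus a combination of the products $\Re(\zeta_\gamma\zeta_{\gamma'})$ with $\gamma\ne\gamma'$. Given the partition, the variables $\Re\zeta_\gamma^2$ have mean zero and variance $4/n$, and they are orthogonal to those products. Lemmas \ref{lem:MW} and \ref{lem:dom}(c) thus give
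\begin{equation}\label{eq:vj}
\EE\sum_\gamma v_j(\gamma)^2\le C2^{-c(k-j)},\qquad\EE\sum_\gamma v_j(\gamma)\le C.
\end{equation}

Consider the integer-valued function $w_\gamma(x)=\sum_{0\le y\le x}s_\gamma(y)$ on $\{0,\dots,\ell-1\}$. Let $\bar w_\gamma$ be its mean and $\delta_\gamma=\dist(\bar w_\gamma,\ZZ)$. The number $\gamma(t_I)$ is half the difference between the means of $w_\gamma$ over the two halves of $I$. By the Haar expansion, the variance of $w_\gamma$ is therefore $\sum_jv_j(\gamma)$. Since $w_\gamma$ takes integer values,
\begin{equation}\label{eq:integer}
\sum_{j=1}^kv_j(\gamma)\ge\delta_\gamma(1-\delta_\gamma)\ge\delta_\gamma/2.
\end{equation}
By \eqref{eq:vj} and Minkowski's inequality, for $0\le j_0\le k$,
\begin{equation}\label{eq:tail}
\EE\sum_\gamma\Big(\sum_{j\le k-j_0}v_j(\gamma)\Big)^2\le C2^{-cj_0}.
\end{equation}
The case $j_0=0$ shows that $\EE\sum_\gamma\delta_\gamma^2\le C$.

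Now fix $j_0$ so large that the right side of \eqref{eq:tail} is at most $2^{-10}$, and let $k\ge j_0$. With probability at least $3/4$, every block has $\sum_{j\le k-j_0}v_j(\gamma)\le1/16$. Put $V_\gamma=\sum_{j>k-j_0}v_j(\gamma)$. By \eqref{eq:vj}, \eqref{eq:integer} and Markov's inequality, the following holds with probability at least $1/2$:
\begin{equation}\label{eq:good}
\sum_\gamma(\delta_\gamma^2+V_\gamma)\le C,\qquad\text{and each $\gamma$ has $\delta_\gamma\le\tfrac14$ or $V_\gamma\ge\tfrac18$.}
\end{equation}

\emph{Step 2: a random profile.} Let $\xi_I$ be independent standard Gaussian variables, and define $\varphi$ by linear interpolation of
\[
\varphi(x/\ell)=\frac x\ell+\sum_{j>k-j_0}2^{(j-k)/2}\sum_{|I|=2^j}\xi_I\,t_I(x),\qquad0\le x\le\ell.
\]
This is a random profile whose law does not depend on $k$. Put $\alpha_\gamma=\sum_x\varphi(x/\ell)s_\gamma(x)$. Given the partition, $\alpha_\gamma$ is, modulo $1$, Gaussian with mean $-\bar w_\gamma$ and variance $V_\gamma$. By \eqref{eq:zeta}, and because $n\ge4$,
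\begin{equation}\label{eq:lazy}
\om(U_\ell(\varphi))=\EE\prod_\gamma\Big(1-\frac2n+\frac2n\cos2\pi\alpha_\gamma\Big)\ge\EE\prod_\gamma\cos^2\pi\alpha_\gamma .
\end{equation}

Let $Z$ be a centred Gaussian variable of variance $V$, and suppose that $|\delta|\le\frac14$ or $V\ge\frac18$. Then
\begin{equation}\label{eq:logcos}
\EE\log\cos^2\pi(\delta+Z)\ge-C(\delta^2+V).
\end{equation}
Indeed, if $V\ge\frac18$ then $Z$ has a bounded density modulo $1$, and $\log\cos^2$ is locally integrable. If $V<\frac18$, then on $\{|Z|\le\frac18\}$ the logarithm is at least $-C(\delta^2+Z^2)$, while for $|z|>\frac18$ the density of $Z$ is at most $CV\e^{-z^2}$.

Average \eqref{eq:lazy} over $\varphi$, restrict to the event \eqref{eq:good}, and apply Jensen's inequality and \eqref{eq:logcos} for each partition. This shows that the mean of $\om(U_{2^k}(\varphi))$ over $\varphi$ is at least $c$, for all $k\ge j_0$. By bounded convergence, $\om(U_{2^k}(\varphi))$ cannot tend to zero for every $\varphi$. \qed

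\section{From the twist to the spin gap}\label{sec:gap}

We return to the general chain, and assume \eqref{eq:GD} throughout.

Choose an orthonormal basis $\Sigma$ of the cell space which consists of eigenvectors of $S^3$, with eigenvalues $q(\cdot)\in\ZZ$, and which $\e^{i\pi S^1}$ permutes up to phases. This permutation is an involution reversing $q$, and we call it the \emph{flip}. We identify diagonal operators with functions of $\sigma\in\Sigma^\ZZ$. Each $\om\in\cG$ defines a stationary, flip-invariant law of $\sigma$, which is ergodic if $\om$ is extremal. A function is \emph{odd} if it changes sign under the flip.

Let $\cM_x(\sigma)$ be the set of $\sigma'$ which agree with $\sigma$ outside $\{x,x+1\}$ and have the same total charge $q$ on these two cells. All non-zero matrix elements of $\tau_xh$ are between such configurations. The charge moved to the right is
\[
\iota_x(\sigma,\sigma')=q(\sigma'_{x+1})-q(\sigma_{x+1}),
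\]
and the move changes $S^3(f)$ by $\nabla f(x)\,\iota_x$. For a real local function $a$, define
\[
\partial a(\sigma,\sigma')=\sum_y\big(\tau_ya(\sigma')-\tau_ya(\sigma)\big),\qquad d_a(\sigma)=\sum_{\sigma'\in\cM_0(\sigma)}\big(\iota_0(\sigma,\sigma')+\partial a(\sigma,\sigma')\big)^2.
\]
The quantity $\inf_a\om(d_a)$ plays the role of the Drude weight.

\subsection{Vanishing of the Drude weight}

\begin{proposition}\label{prop:drude}
Assume condition (ii) of Theorem \ref{thm:twist}. For every $\eps>0$ there is a local function $a$ such that $\om(d_a+|a|)<\eps$ for all $\om\in\cG$.
\end{proposition}

\begin{proof}
Fix $\om\in\cG$ and write $\EE$ for expectation under the law of $\sigma$. Consider the real Hilbert space of functions of pairs $(\sigma,\sigma')$ with $\sigma'\in\cM_0(\sigma)$, with inner product $\EE\sum_{\sigma'}FF'$. Let $J$ be the component of $\iota_0$ orthogonal to all the $\partial a$, and let $J_x$ be its translates. Then
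\[
\inf_a\om(d_a)=\|J\|^2=\EE\,k,\qquad\text{where }k(\sigma)=\sum_{\sigma'\in\cM_0(\sigma)}J\,\iota_0 .
\]
We show that $\EE\,k=0$. For local $a$ define the square-integrable function
\[
\cD a(\sigma)=\sum_x\sum_{\sigma'\in\cM_x(\sigma)}J_x(\sigma,\sigma')\big(a(\sigma')-a(\sigma)\big).
\]
By stationarity, $\EE\,\cD a=\langle J,\partial a\rangle=0$.

We first pass to the extremal components $\om'$ of $\om$. The operator $\cD$ commutes with shifts, and it obeys the Leibniz rule on products of functions whose supports are at distance at least $2$. Apply $\EE\,\cD=0$ to $a\cdot\frac1R\sum_{R\le y<2R}\tau_yb$, where $a,b$ are local, and let $R\to\infty$. With $\cI$ the invariant $\sigma$-algebra, this gives
\[
\EE\big[\cD a\;\EE[b\mid\cI]\big]+\EE\big[a\;\EE[\cD b\mid\cI]\big]=0.
\]
If $a$ is odd then $\EE[a\mid\cI]=0$, because each $\om'$ is flip-invariant, and the second term vanishes. As $b$ is arbitrary, $\EE[\cD a\mid\cI]=0$. The odd local functions form a space of countable dimension. So for almost every $\om'$, with expectation $\EE'$, the function $J$ is square-integrable and $\EE'\cD a=0$ for all odd local $a$.

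Fix such an $\om'$, and a profile $\varphi$ as in (ii). Put $\varphi_\ell(x)=\varphi(x/\ell)$ and $\Theta=2\pi\sum_{0\le x<\ell}\varphi_\ell(x)q(\sigma_x)$. Since the charges are integers, a move at $x$ changes $\Theta$ by $2\pi\nabla\varphi_\ell(x)\iota_x$ modulo $2\pi$. Taylor expansion, for the odd function $a=\sin\Theta$, gives
\[
0=\EE'\cD a=2\pi\,\EE'\Big[\cos\Theta\sum_x\nabla\varphi_\ell(x)\,\tau_xk\Big]+O(1/\ell).
\]
The function $\varphi'$ is piecewise constant with integral $1$. By the ergodic theorem, the sum therefore converges in $L^2$ to $\EE'k$. Also $\EE'\cos\Theta=\om'(U_\ell(\varphi))$, by flip invariance. Hence
\[
\om'(U_\ell(\varphi))\;\EE'k\to0,
\]
and (ii) forces $\EE'k=0$. Thus $\EE\,k=0$.

So there is an $a$ with $\om(d_a)<\eps/2$. By convexity and flip invariance we may replace $a$ by its odd part. We then replace it by the average of many consecutive translates. This leaves $d_a$ unchanged and, since $\EE[a\mid\cI]=0$, makes $\om(|a|)<\eps/2$.

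Finally we make the choice uniform in $\om$. By compactness there are $a_1,\dots,a_r$ with $\min_i\om(d_{a_i}+|a_i|)<\eps$ on $\cG$. The minimax theorem gives convex weights $\lambda_i$ with $\sum_i\lambda_i\,\om(d_{a_i}+|a_i|)<\eps$ for all $\om\in\cG$. By convexity, $a=\sum_i\lambda_ia_i$ has the required property.
\end{proof}

\subsection{Improving Gaussian domination}

For $\ell\ge1$, let $\cF_\ell$ be the set of $f:\ZZ_N\to[-1,1]$ with $|\nabla f|\le\ell^{-1}$ and $|\nabla\nabla f|\le\ell^{-2}$. Let $|f|_\ell$ be the number of cells within distance $\ell$ of the support of $f$. We say that the ring has property $\mathsf P(\mu,\rho,\ell)$ if
\[
S^3(f)\le\frac{K_N}\mu+\rho\,|f|_\ell\qquad\text{for all }f\in\cF_\ell.
\]
By \eqref{eq:GD}, property $\mathsf P(\mu,\chi\mu,1)$ holds for every $\mu>0$. Our aim is to send $\rho$ to zero while keeping $\mu$ positive.

\begin{lemma}\label{lem:step}
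There are constants $C_0,C_1$ with the following property. Suppose that $\mathsf P(\mu,\rho,\ell)$ holds and $\theta\in(0,1)$, and that $\ell'=\theta/(C_0\rho)$ satisfies $C_0\ell\le\ell'\le N/C_0$.
\begin{enumerate}
\item[(a)] Property $\mathsf P(\mu',\rho',\ell')$ holds with
\[
\mu'=\frac\mu{1+\sqrt\theta},\qquad\rho'=C_1\rho\Big(\sqrt\theta+\frac\rho{\mu\theta^4}\Big).
\]
\item[(b)] Assume also condition (ii), that $\rho=\chi\mu$, and that $\mu$ is small enough in terms of $\theta$. Then $\mathsf P(\mu/4,\,C_1\rho\sqrt\theta,\,\ell')$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: blocks.} Take a smooth partition of unity $(\psi_j)$ on the ring, formed from translates of a bump function with spacing between $\ell'$ and $2\ell'$, in which only neighbouring bumps overlap. Then $\tilde\psi_j=\psi_{j-1}+\psi_j+\psi_{j+1}$ equals $1$ on the support of $\psi_j$.

Fix a non-zero $f\in\cF_{\ell'}$. From now on $j$ ranges over the $m$ indices with $f\psi_j\ne0$, so that
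\begin{equation}\label{eq:m}
m\le C|f|_{\ell'}/\ell'.
\end{equation}
Let $(f_j)$ be either of the two families $(f\psi_j)$ and $(\tilde\psi_j/3)$, and put $B_j=S^3(f_j)$. In both cases $\sum_j|f_j|\le1$, $|\nabla f_j|\le C/\ell'$ and $|\nabla\nabla f_j|\le C/\ell'^2$. Moreover $f_j$ and $\nabla f_j$ are supported in an interval $I_j$ of length at most $C\ell'$, and these intervals have bounded overlap.

We fix $C_0$ so large that, for all $s_j\in\{0,\pm1\}$, the function $\sum_js_jf_j$ lies in $\cF_\ell$ and $\rho|\sum_js_jf_j|_\ell\le\theta\sum_j|s_j|$. The hypothesis then gives
\begin{equation}\label{eq:signs}
\sum_j\big(s_jB_j-\theta|s_j|\big)\le K_N/\mu.
\end{equation}

\emph{Step 2: choosing the signs by a measurement.} Let $\tilde B_j$ be any real diagonal operators, and let $\eta(t)=\cos(\pi t/2)1_{\{|t|\le1\}}$. For $y\in\RR^m$ put
\[
W_y=\prod_j\theta^{-1/2}\eta\big((\tilde B_j-y_j)/\theta\big).
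\]
Then $\int W_y^2\dd y=1$, and
\[
0\le1-\int W_y(\sigma)W_y(\sigma')\dd y\le\frac{\pi^2}{8\theta^2}\sum_j\big(\tilde B_j(\sigma')-\tilde B_j(\sigma)\big)^2.
\]
A Hermitian matrix is bounded above by the diagonal matrix of its absolute row sums. Applied to $\int W_yK_NW_y\dd y-K_N$, this gives the localization estimate
\begin{equation}\label{eq:IMS}
\int W_yK_NW_y\dd y\le K_N+\frac C{\theta^2}\,\cE,\qquad\cE(\sigma)=\sum_x\sum_{\sigma'\in\cM_x(\sigma)}\sum_j\big(\tilde B_j(\sigma')-\tilde B_j(\sigma)\big)^2.
\end{equation}
Let $s_j=\operatorname{sgn}y_j$ if $|y_j|>2\theta$, and $s_j=0$ otherwise. Where $W_y\ne0$ we have $|\tilde B_j-y_j|\le\theta$, and therefore $s_j\tilde B_j-\theta|s_j|\ge(|\tilde B_j|-3\theta)_+$. Multiply \eqref{eq:signs} on both sides by $W_y$ and integrate over $y$. Using \eqref{eq:IMS} we get
\begin{equation}\label{eq:measured}
\sum_j\big(|B_j|-3\theta\big)_+\le\frac{K_N}\mu+\frac{C\,\cE}{\mu\theta^2}+2\sum_j|\tilde B_j-B_j|.
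\end{equation}

For (a) take $\tilde B_j=B_j$. Then $\cE\le Cm/\ell'$, so the right side of \eqref{eq:measured} is at most
\[
\Xi=\frac{K_N}\mu+\frac{Cm}{\mu\theta^2\ell'}.
\]

For (b) let $a$ be given by Proposition \ref{prop:drude}, and take $\tilde B_j=B_j+\sum_y\nabla f_j(y)\,\tau_ya$. A move at $x$ changes $\tilde B_j$ by $\nabla f_j(x)(\iota_x+\partial a)+O_a(\ell'^{-2})$. It has no effect unless $x$ is within distance $O_a(1)$ of $I_j$. With $\Lambda=\bigcup_jI_j$, and for large $\ell'$, it follows that
\[
\cE\le\frac C{\ell'^2}\sum_{x\in\Lambda}\tau_xd_a+\frac{C_am}{\ell'^3},\qquad\sum_j|\tilde B_j-B_j|\le\frac C{\ell'}\sum_{x\in\Lambda}\tau_x|a|.
\]
Here $\mu\ell'=\theta/(C_0\chi)$. By Lemma \ref{lem:compact}, applied to $d_a+|a|$, the last two terms of \eqref{eq:measured} add up to at most
\[
C_\theta\,\eps m+\frac{C_{\theta,a}}{\ell'}(K_N+m).
\]
Choose $\eps$ with $C_\theta\eps\le\theta^2/2$. Then choose $\mu$ small, which makes $\ell'$ large. The right side of \eqref{eq:measured} is then at most
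\[
\Xi=\frac{2K_N}\mu+\theta^2m.
\]

\emph{Step 3: small charges.} This step is where the non-abelian symmetry is essential. In either case $\Xi$ is rotation invariant. So, with $B_j=S^3(f\psi_j)$ and $A_j=S^1(\tilde\psi_j/3)$, we have proved that
\begin{equation}\label{eq:both}
\sum_j\big(|B_j|-3\theta\big)_+\le\Xi,\qquad\sum_j\big(|A_j|-3\theta\big)_+\le\Xi.
\end{equation}
The unitary $V_j=\e^{3\pi iA_j}$ is a half-turn on the support of $\psi_j$, so $V_j^*B_jV_j=-B_j$. Let $\langle\cdot\rangle$ denote expectation in a unit vector $\Phi$, and put $\nu_j=\langle(|A_j|-3\theta)_+\rangle$. Since
\[
|\e^{3\pi it}-1|^2\le C\theta^2+C(|t|-3\theta)_+,
\]
we have $\|V_j\Phi-\Phi\|\le C\theta+C\sqrt{\nu_j}$.

Let $g(t)$ be the point of $[-3\theta,3\theta]$ closest to $t$. The function $g$ is odd, so $g(B_j)$ has opposite expectations in $\Phi$ and in $V_j\Phi$. Therefore
\[
\langle g(B_j)\rangle\le3\theta\,\|V_j\Phi-\Phi\|\le C\theta^2+C\theta\sqrt{\nu_j}\le\sqrt\theta\,\nu_j+C\theta^{3/2}.
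\]
Now $t\le g(t)+(|t|-3\theta)_+$ and $\sum_jB_j=S^3(f)$. Summing over $j$ and using \eqref{eq:both},
\[
S^3(f)\le(1+\sqrt\theta)\,\Xi+C\theta^{3/2}m.
\]
Inserting \eqref{eq:m} and $1/\ell'=C_0\rho/\theta$ gives both (a) and (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:twist}}

\emph{(ii) implies (i).} Apply Lemma \ref{lem:step}(b) to $\mathsf P(\mu,\chi\mu,1)$, with a small $\theta=\theta_*$ and a correspondingly small $\mu$. For large $N$ this gives $\mathsf P(\mu_0,\rho_0,\ell_0)$ with
\[
z_0:=\frac{\rho_0}{\mu_0}=4C_1\chi\,\theta_*^{1/2},\qquad\rho_0\ell_0=\frac{C_1}{C_0}\,\theta_*^{3/2}.
\]
Define recursively, with $z_k=\rho_k/\mu_k$,
\[
\theta_k=z_k^{2/9},\qquad\ell_{k+1}=\frac{\theta_k}{C_0\rho_k},\qquad\mu_{k+1}=\frac{\mu_k}{1+z_k^{1/9}},\qquad\rho_{k+1}=2C_1\rho_kz_k^{1/9}.
\]
These are the parameters produced by Lemma \ref{lem:step}(a), since $z_k/\theta_k^4=\sqrt{\theta_k}=z_k^{1/9}$. As long as $z_k\le1$,
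\[
2C_1z_k^{10/9}\le z_{k+1}\le4C_1z_k^{10/9}.
\]
If $\theta_*$ is small, then $z_k$ decreases to zero faster than geometrically, and $\mu_k$ decreases to a limit $\mu_\infty>0$. Moreover,
\[
\frac{\ell_1}{\ell_0}\ge c\,\theta_*^{1/9-3/2},\qquad\frac{\ell_{k+1}}{\ell_k}=\frac{\theta_k}{\theta_{k-1}}\,\frac{\rho_{k-1}}{\rho_k}\ge c\,z_{k-1}^{2/81-1/9}\quad(k\ge1).
\]
So for small $\theta_*$ we have $\ell_{k+1}\ge C_0\ell_k$ and $\theta_k\le\frac12$ for all $k$. By induction, $\mathsf P(\mu_k,\rho_k,\ell_k)$ holds whenever $\ell_k\le N/C_0$.

Given a large $N$, take the last such $k$. Then $\rho_kN<C_0\rho_k\ell_{k+1}=\theta_k\le\frac12$. The choices $f=\pm1$ give
\[
\pm S^3(1)\le\frac{K_N}{\mu_\infty}+\frac12 .
\]
The operator $S^3(1)$ commutes with $K_N\ge0$ and has integer spectrum. Hence $K_N\ge\frac12\mu_\infty|S^3(1)|$.

\emph{(i) implies (iii).} Let $\om\in\cG$ be extremal. By Lemma \ref{lem:conseq}(c), the partial sums of the stationary sequence $q(\sigma_x)$ are bounded in $L^2$. If $-F$ is a weak limit point of their Ces\`aro means, then $q(\sigma_0)=\tau_1F-F$. The function $\e^{2\pi iF}$ is shift invariant, hence constant. Summation by parts gives
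\[
\sum_{0\le x<\ell}\frac x\ell\,q(\sigma_x)=\tau_\ell F-\frac1\ell\sum_{x=1}^\ell\tau_xF.
\]
The last average converges to a constant by the ergodic theorem. So, for the linear profile, $U_\ell(\varphi)$ converges in probability to a constant of modulus one.

Since (iii) clearly implies (ii), the proof is complete. \qed

\end{document}
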